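# Effective-field approximation with positive weights and guaranteed accuracy for inhomogeneous 2D spin models, including the critical point

Claude

*Autonomous unpublished manuscript*

A deterministic effective-field method is derived for classical spin models on an $L\times L$ lattice with position-dependent interactions. It only discards spin configurations and gives positive weights to the remaining ones, and it returns the partition function with a prescribed relative error $\varepsilon$. Its cost is shown to be polynomial in $L$, in $\ln(1/\varepsilon)$, and in the number of states of any matrix-product factorization of the block partition functions with relative error $\varepsilon$. This factorization need not be known or positive. For inhomogeneous, possibly frustrated, Potts models with $q\le4$, and for Ising ferromagnets in arbitrary fields, the cost is $\exp O\big(\ln L+\sqrt{\ln L\,\ln(1/\varepsilon)}\big)$ for all couplings up to and including the critical one.

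## 1 Introduction

Exact summation of a two-dimensional partition function by the transfer matrix takes a time exponential in the width of the lattice. Effective-field methods avoid this by describing the part already summed with a limited number of states. The idea goes back to Kramers and Wannier [1]. It became systematic in Baxter's corner transfer matrices [2], in the cluster transfer-matrix method [3], and in White's density matrix renormalization group (DMRG) [4], which Nishino carried over to classical models [5]. The later tensor renormalization methods [6, 7] sum the lattice block by block.

Šurda [8] obtained the cluster method and a variant of DMRG for inhomogeneous lattices from one requirement: the matrices reducing the number of states should leave a pair of left and right functions unchanged. The reduced weights are then exact only in the environment from which they were built, and no estimate of the final error follows. The weights are positive in the cluster method but may have either sign in DMRG. The fast convergence of DMRG is usually explained by density-matrix spectra taken from integrable models and conformal field theory [9, 10].

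Proven costs have come from other directions. Deterministic algorithms based on the decay of correlations [11, 12], or on expansions about the Bethe approximation [13], are polynomial in $L$ and $1/\varepsilon$, but their assumptions fail at a critical point. Monte Carlo is polynomial for Ising ferromagnets with fields of one sign [14]. For homogeneous critical Potts models, its relaxation time was shown to be polynomial for $q=2,3$ and at most $L^{O(\ln L)}$ for $q=4$ [15, 16]. Random reduction of states [17–19] replaces the truncation error by a statistical one. Two-sided bounds on tensor-network contractions were recently examined numerically in [20].

Here the requirement of [8] is replaced by one which holds in all retained environments at once. Three results follow.

- **(A)** For arbitrary positive weights, the partition function is obtained with a guaranteed error, Eq. (5).
- **(B)** The number of states is polynomial in $L$, $\ln(1/\varepsilon)$ and the approximate rank of the block functions, Eq. (11).
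- **(C)** For the Potts and Ising models of Section 3, the cost is at most $L^{C(\alpha)}\varepsilon^{-\alpha}$ for every $\alpha>0$, uniformly up to and at the critical point, Eq. (19).

Apart from the zero-field Ising model, which is solvable by Pfaffians, we know of no published deterministic polynomial algorithm for these models at criticality.

Section 2 sets up the method and proves (A). Section 3 derives (B) and (C). Section 4 treats thermal averages, low temperatures and the limitations of the results.

## 2 Method

Let the spins take $q$ values on the sites of $\{0,\dots,L\}^2$, where $L\ge4$ is a power of two. The boundary spins are fixed arbitrarily, and

$$Z=\sum_{\{\sigma\}}\prod_\square W_\square(\sigma_\square),\tag{1}$$

where each plaquette has its own positive weight. Smaller lattices with a free boundary are included by putting $W=1$ outside them. We fix $0<\varepsilon\le1/10$ and put $\eta=\varepsilon/L^2$. The letter $C$ denotes constants independent of $L$, $\varepsilon$ and the individual weights.

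For $r=1,2,4,\dots,L$, divide the lattice into square *blocks* of size $r$. A *side* $e$ consists of the $r-1$ sites between two neighbouring corners. It is *inner* if it does not lie on the boundary of the lattice. Let $Z_B$ be the exact partition function of the plaquettes of a block $B$, as a function of the spins on its contour.

At each scale, a side carries a set $S_e$ of retained configurations with weights $g_e>0$, which represent the effective field. A block carries a positive function $T_B$ of its corner spins and of the retained configurations of its sides. The reduced partition function is

$$\sum_{\text{corner spins}}\ \sum_{\{\tau_e\in S_e\}}\ \prod_{e\ \text{inner}}g_e(\tau_e)\prod_BT_B .\tag{2}$$

A boundary side has only its prescribed configuration. For $r=1$ the sides are empty, $g_e=1$ and $T_B=W_\square$.

The passage from $r$ to $2r$ has two steps. First, four blocks $B_i$ are joined by summing over their common corner and the four sides $e_i$ between them:

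$$T_B=\sum_{\sigma}\sum_{\{\tau_i\in S_{e_i}\}}\prod_{i=1}^4g_{e_i}(\tau_i)\,T_{B_i}.\tag{3}$$

A new inner side consists of two old ones, $e'$ and $e''$, and the site between them. It receives the set $\tilde S_e=S_{e'}\times\{1,\dots,q\}\times S_{e''}$ and the weight $\tilde g_e=g_{e'}g_{e''}$. This step is exact.

Second, the sets $\tilde S_e$ are reduced. For an inner side between $B$ and $B'$, put

$$F(\xi,\tau)=\tilde g_e(\tau)\,T_B(\tau,\xi)\,T_{B'}(\tau,\xi),\qquad\tau\in\tilde S_e .$$

Here $\xi$ runs over all configurations of the contour of $B\cup B'$ whose six sides lie in their sets $\tilde S$. We insert between the two blocks a diagonal matrix $P(\tau)\ge0$ with few nonzero elements, such that

$$\boxed{\ \Big|\sum_\tau F(\xi,\tau)P(\tau)-\sum_\tau F(\xi,\tau)\Big|\le\eta\sum_\tau F(\xi,\tau)\quad\text{for every }\xi.\ }\tag{4}$$

Then $S_e$ is the support of $P$, and $g_e=\tilde g_eP$. The output $\tilde Z$ is the value of $T_B$ for $r=L$.

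To estimate the error, insert the matrices of one scale successively. Before any insertion, (2) is a linear combination of the sums $\sum_\tau F(\xi,\tau)$ with nonnegative coefficients. The insertion therefore multiplies it by a number in $[1-\eta,1+\eta]$. There are fewer than $\sum_{r=2,4,\dots}2(L/r)^2=2L^2/3$ insertions, and $|\ln(1\pm\eta)|\le3\eta/2$. Hence

$$e^{-\varepsilon}Z\le\tilde Z\le e^{\varepsilon}Z,\tag{5}$$

which is result (A).

The same argument applies inside a single block with a fixed contour. Indeed, a configuration in $\tilde S_e$ restricts to retained configurations on all the smaller sides contained in $e$. Thus, wherever $T_B$ is defined,

$$e^{-\varepsilon}Z_B\le T_B\le e^{\varepsilon}Z_B.\tag{6}$$

It remains to construct $P$. Define

$$D(\xi,\tau)=\frac{F(\xi,\tau)}{\sum_{\tau'}F(\xi,\tau')},\quad s(\tau)=\max_\xi D(\xi,\tau),\quad\bar s=\sum_\tau s(\tau),\quad p=\frac s{\bar s},\quad f=\frac Ds .\tag{7}$$

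The number $\bar s$ is the total sensitivity of [21]. We have $0<f\le1$. Write $P=p'/p$ with a probability vector $p'$, and denote summation over $\tau$ by a dot. Then (4) becomes

$$|(p'-p)\cdot f(\xi)|\le\eta/\bar s\quad\text{for every }\xi.\tag{8}$$

Suppose that $f=f_0+f_1$, where $f_0$ has rank at most $j-1$ and all elements of $f_1$ are at most $\beta$ in modulus. We treat $f_0$ exactly by Carathéodory's reduction, as in positive quadrature rules [22]. For $f_1$ we use derandomized sampling in the manner of [23]. A related deterministic compression was used for counting at high temperature in [24].

The probability vectors $u$ satisfying $u\cdot f_0(\xi)=p\cdot f_0(\xi)$ for all $\xi$ form a polytope containing $p$. It is defined by at most $j$ independent equations, so its vertices have at most $j$ nonzero components. If $\beta=0$, any vertex solves (8). Otherwise, on this polytope,

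$$x_u(\xi)=\frac{(u-p)\cdot f(\xi)}{2\beta}=\frac{(u-p)\cdot f_1(\xi)}{2\beta}\in[-1,1].$$

Let $R$ be the number of configurations $\xi$, and put

$$\lambda=\min\Big\{\frac12,\frac{\eta}{4\beta\bar s}\Big\},\qquad M=\lceil\lambda^{-2}\log_22R\rceil .$$

We choose vertices $u_1,\dots,u_M$ in turn. With $w_i^\pm(\xi)=\prod_{l\le i}(1\pm\lambda x_{u_l}(\xi))$, the next vertex is required to satisfy

$$\sum_\xi\big(w_i^+(\xi)-w_i^-(\xi)\big)\,x_{u_{i+1}}(\xi)\le0 .$$

Such a vertex exists, because the left-hand side is affine in $u_{i+1}$ and vanishes at $p$. To find it, start at $p$ and move along a null vector of the equations, supported on the nonzero components, until one component vanishes. Take the direction in which the affine function does not increase. At most $|\tilde S_e|$ such moves are needed.

By construction, $\sum_\xi(w_i^++w_i^-)$ never exceeds its initial value $2R$. Since $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$,

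$$\lambda\Big|\sum_{i=1}^Mx_{u_i}(\xi)\Big|-M\lambda^2\le\ln2R .$$

The mean $p'$ of the vertices thus satisfies $|(p'-p)\cdot f(\xi)|\le4\beta\lambda\le\eta/\bar s$, which is (8). As $R\le q^{3L}$, the number of retained states is

$$|S_e|\le jM\le C\,Lj\,\big(1+\beta^2\bar s^2/\eta^2\big).\tag{9}$$

Two choices of the decomposition will be used.

**(i)** Take $f_0=0$, so that $j=1$ and $\beta=1$.

**(ii)** Apply Gaussian elimination with complete pivoting to $f$. After $j-1$ steps, take for $f_1$ the remaining Schur complement, completed by zeros. Then $f_0$ has rank at most $j-1$, and $\beta=\beta_j$ is the modulus of the next pivot.

Choice (i) is the first stage of (ii). The method runs through all stages and uses the one for which the bound (9) is smallest. It needs no information about the model besides the weights.

If all $|S_e|$ and $M$ are at most $m$, each array has $O(m^{14})$ elements. The whole calculation then takes $L^2m^{O(1)}$ arithmetic operations.

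For rational weights the number of digits can also be kept polynomial. After each insertion, drop the states whose weighted term in (4) is below $\eta/|S_e|$ of the whole sum for every $\xi$. Round $g_e$ and $T_B$ to $O(\ln(L/\varepsilon))$ significant digits. This adds $O(L^2)$ factors $1\pm\eta$, which are absorbed by decreasing $\eta$ by a constant factor. The functions $T_B$ and the sums in (4) approximate true partition functions, so the logarithms of all retained weights are polynomially bounded. The vertices can then be found by linear programming.

## 3 Some results derived from the requirement (4)

### Number of states

Regard $Z_B(\tau,\xi)$ as a matrix between the spins $\tau$ of one side and the spins $\xi$ on the rest of the contour. Let $k(\delta)$ be the least integer such that, for every block and inner side, some real matrix of rank at most $k(\delta)$ has all its elements within a factor $1\pm\delta$ of those of $Z_B$.

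This includes the matrix-product assumption of [2, 8], applied to the contour of a block. Suppose that $Z_B$ is approximated in this sense by the trace of a product of four real $\chi\times\chi$ matrices, each depending on one side and its corners. Then $k(\delta)\le q^2\chi^2$.

Take $\varepsilon\le\delta\le1/10$ and write $k=k(\delta)$. The elementwise product of two matrices of rank $k$ has rank at most $k^2$. By (6), the matrix $F$ is therefore approximated within a factor $1\pm5\delta$ by a matrix of rank at most $k^2$. So are $D$ and $f$, which differ from $F$ by rescaling of rows and columns.

Let $\hat D$ be the approximation of $D$, so that $D/2\le\hat D\le3D/2$. Among its rows choose a basis $\xi_1,\xi_2,\dots$ of maximal volume. By Cramer's rule, every row is a combination of these with coefficients in $[-1,1]$. Hence $s(\tau)\le2\sum_i\hat D(\xi_i,\tau)$, and summation over $\tau$ gives

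$$\bar s\le3k^2.\tag{10}$$

Next put $j_0=k^2\lceil\log_2(1/(5\delta))\rceil$. If the elimination ends before $j_0$ pivots have been used, we have $\beta=0$ at a stage $j\le j_0$. Otherwise $\beta_1\cdots\beta_{j_0}$ is the modulus of the determinant of a $j_0\times j_0$ submatrix of $f$. All singular values of this submatrix are at most $j_0$, and all but $k^2$ of them are at most $5\delta j_0$. Consequently

$$\min_{j\le j_0}\beta_j\le j_0(5\delta)^{1-k^2/j_0}\le10j_0\delta .$$

We substitute these estimates into (9), with $\delta=1/10$ for choice (i) and $\delta=\varepsilon$ for choice (ii). This gives result (B).

*For any positive weights, the method attains (5) in $L^2m^{O(1)}$ operations with at most $m$ states per side, where*

$$m\le CL^5\min\big\{k(1/10)^4\,\varepsilon^{-2},\ \ k(\varepsilon)^{10}\ln^3(1/\varepsilon)\big\}.\tag{11}$$

### Rank of the block functions

From now on the interactions are between nearest neighbours. Each bond weight and site weight is assigned to one adjacent plaquette. We estimate $k(\delta)$ by cutting a block into layers, an idea used for elliptic Green's functions in [25].

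Let $B=\{0,\dots,r\}^2$, let $e$ be its lower side, and fix an integer $n\ge4$. If $r<4n$, the rank is at most $q^{4n}$. Otherwise put $d(x)=\min(x,r-x)$ and define contours $\Gamma_0=e,\Gamma_1,\dots,\Gamma_n$ by the heights

$$y_i(x)=i+\lfloor i\,d(x)/(2n)\rfloor,\qquad0<x<r .\tag{12}$$

A height changes by at most one between neighbouring columns, so each contour separates the interior sites below it from those above it. Further, $y_n\le r/2$ and

$$d/(2n)<y_{i+1}-y_i\le2+d/(2n).$$

Fix the $2n+2$ spins at $(0,y)$ and $(r,y)$ with $0\le y\le n$. Then

$$Z_B=A_0A_1\cdots A_{n-1}A_n .\tag{13}$$

For $i<n$, the element $A_i(\zeta,\zeta')$ is the partition function of the layer with spins $\zeta$ on $\Gamma_i$ and $\zeta'$ on $\Gamma_{i+1}$. The positive matrix $A_n$ contains the rest of the block. Let $X$ be an upper bound for the cross-ratios

$$\frac{A_i(\zeta,\zeta')A_i(\omega,\omega')}{A_i(\zeta,\omega')A_i(\omega,\zeta')},\qquad i<n .$$

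These are unaffected by rescaling of rows and columns.

The normalized product $\prod_{i<n}A_i(\zeta_i,\zeta_{i+1})$ is the law of a Markov chain. Denote its marginals by $\mu_i$ and $\mu_{i,i+1}$, and put $a_i=\mu_{i,i+1}/(\mu_i\mu_{i+1})$. The kernel $a_i$ is a rescaling of $A_i$, and its mean in either argument is one. Averaging the cross-ratio inequalities over $\omega$ and $\omega'$ gives $1/X\le a_i\le X$.

Consider $a_i$ as an operator from $L^2(\mu_{i+1})$ to $L^2(\mu_i)$. Its squared Hilbert–Schmidt norm is at most $X$. For every integer $\kappa\ge1$ it therefore differs from an operator of rank at most $\kappa$ by a remainder $a_i'$ with $\|a_i'\|\le\sqrt{X/\kappa}$.

The composition $a=a_0a_1\cdots a_{n-1}$ has a kernel which is a rescaling of $A_0\cdots A_{n-1}$ and is at least $1/X$. By telescoping,

$$a-a_0\,a_1'\cdots a_{n-2}'\,a_{n-1}$$

has rank at most $n\kappa$. The rows of $a_0$ and the columns of $a_{n-1}$ have $L^2$ norms at most $\sqrt X$. Hence the subtracted kernel is at most $X(X/\kappa)^{(n-2)/2}$ in modulus, and the relative error is at most $X^2(X/\kappa)^{(n-2)/2}$.

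This error does not exceed $\delta$ if $\kappa\ge X^3\delta^{-2/(n-2)}$. Multiplication by the positive matrix $A_n$ preserves the relative error. Allowing for all values of the fixed spins, we obtain

$$k(\delta)\le q^{4n}\,n\,\big\lceil X^3\delta^{-2/(n-2)}\big\rceil,\tag{14}$$

where $X$ is taken over all blocks, sides and fixed spins.

### Potts and Ising models up to the critical point

Let the spins take values in $\mathbb Z_q$, and give the bond $b=(x,y)$ the weight

$$1+v_b\,\mathbf 1[\sigma_x-\sigma_y=\alpha_b],\qquad0\le v_b\le v_* .\tag{15}$$

For $q=2,3,4$ we take the critical value $v_*=\sqrt q$. For $q>4$ we take any fixed $v_*<\sqrt q$. Two classes are considered.

**(a)** The shifts $\alpha_b\in\mathbb Z_q$ are arbitrary and there is no field. This includes inhomogeneous Potts ferromagnets and frustrated Potts gauge glasses.

**(b)** $q=2$, all $\alpha_b=0$, and the fields are arbitrary, of either sign. This is the Ising ferromagnet with couplings $0\le K_b\le K_c=\frac12\ln(1+\sqrt2)$.

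We use the FKG inequality for the random-cluster model, and its monotonicity in the couplings and boundary conditions [26]. We also use the following known estimate. For the homogeneous model with parameter $v_*$ on $Q_{2\rho}=\{-2\rho,\dots,2\rho\}^2$ with wired boundary,

$$\Pr\big(\text{no open path joins }Q_\rho\text{ to }\partial Q_{2\rho}\big)\ge c_0>0\quad\text{for all }\rho\ge1.\tag{16}$$

For $q\le4$, this is the dual circuit form of the crossing estimate in [27, Theorems 3 and 4]. For $v_*<\sqrt q$, it follows from the exponential decay of connections in wired boxes below the critical point [28, 29].

Consider one layer. Remove all its bonds having an end in a column with $d(x)<32n$. The layer has bounded height there, so only $O(n)$ bonds are removed, and the cross-ratios change by at most a factor $e^{Cn}$. Factors depending only on $\zeta$ or only on $\zeta'$ are omitted. Call the resulting matrix $A$. If no column remains, its cross-ratios equal one.

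In the remaining columns draw the middle contour $\Gamma$ at height $\lfloor(y_i+y_{i+1})/2\rfloor$. Its height also changes by at most one per column, so it separates $\zeta$ from $\zeta'$. Let $\nu_{\zeta\zeta'}$ be the distribution of the spins on $\Gamma$.

We first show that in case (a) there is a probability distribution $\nu_*$, independent of $\zeta$ and $\zeta'$, with

$$\nu_{\zeta\zeta'}\ge\theta\,\nu_*,\qquad\theta\ge c_0^{\,64n\log_2r}.\tag{17}$$

The argument uses the exploration coupling of [30] and the treatment of frustration in [31].

Expand the product of the weights (15) over sets $O$ of open bonds. Let $\phi$ be the wired random-cluster measure, proportional to $q^{N(O)}\prod_{b\in O}v_b$, where $N(O)$ counts the clusters without fixed sites. It depends neither on $\zeta,\zeta'$ nor on the shifts. The open bonds of the spin model have the law $\phi(\cdot\,|\,\mathcal E)$. Here $\mathcal E$ is the event that their constraints are compatible with each other and with $\zeta,\zeta'$. This event is decreasing.

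Sample $O$ from $\phi$ and $O'$ from $\phi(\cdot\,|\,\mathcal E)$ bond by bond, using a common uniform variable for each bond. Always take a bond touching the sites already known to be connected in $O$ to the fixed sites. Monotonicity and the FKG inequality keep $O'\subset O$.

When the procedure stops, the cluster $\mathcal K$ of the fixed sites in $O$ is known, and all bonds leaving it are closed in both configurations. The spins outside $\mathcal K$ then follow the Gibbs distribution on the complement of $\mathcal K$ with free boundary. Neither this distribution nor the law of $\mathcal K$ depends on $\zeta,\zeta'$. This proves the first inequality in (17), with $\theta=\phi(\mathcal K\cap\Gamma=\emptyset)$.

To bound $\theta$, attach to the point of $\Gamma$ in column $x$ the radius $\rho=\lfloor d(x)/(32n)\rfloor$. The layer has height greater than $16\rho$ there, so the square of radius $2\rho$ about this point contains only free sites. By (16) and monotonicity, the square of radius $\rho$ is not connected to the boundary of the larger one with probability at least $c_0$.

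The columns with $2^l\le\rho<2^{l+1}$ form at most two intervals, each of length at most $32n\,2^l$. The corresponding part of $\Gamma$ is therefore covered by $64n$ of the smaller squares. There are at most $\log_2r$ values of $l$. All the events are decreasing, so the FKG inequality gives the second inequality in (17).

Now let $Y$ be the cross-ratio of $A$ for $\zeta,\zeta',\omega,\omega'$. Since $\Gamma$ separates the two contours, at every configuration of $\Gamma$ we have

$$\nu_{\zeta\omega'}\,\nu_{\omega\zeta'}=Y\,\nu_{\zeta\zeta'}\,\nu_{\omega\omega'}\ge Y\theta^2\nu_*^2 .$$

Take square roots and sum. The Cauchy–Schwarz inequality gives $1\ge\sqrt Y\,\theta$, that is, $Y\le\theta^{-2}$.

Case (b) is reduced to zero field as follows. Write the spins as $\pm1$, and denote the uniform configurations by $+$ and $-$. For $\zeta\ge\omega$, the ratio $A(\zeta,\cdot)/A(\omega,\cdot)$ is the average of an increasing function of the free spins. By the FKG inequality it is increasing in its second argument. For arbitrary $\zeta,\omega$, put

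$$V=\ln\frac{A(+,\cdot)}{A(-,\cdot)},\qquad U=\ln\frac{A(\zeta,\cdot)}{A(\omega,\cdot)} .$$

Both $V+U$ and $V-U$ are then increasing. Hence $|U(\zeta')-U(-)|\le V(+)-V(-)$ for every $\zeta'$, and every cross-ratio is at most $\exp2[V(+)-V(-)]$.

Merge the two contours into single spins $\sigma$ and $\sigma'$. Their weight is proportional to $\exp(K\sigma\sigma'+h\sigma+h'\sigma')$, where $4K=V(+)-V(-)$. Add the field $-h$ on $\sigma$. Switching $\sigma'$ from $-$ to $+$ then changes $\langle\sigma\rangle$ by $2\tanh K$.

Ding, Song and Sun [32, Theorem 1.1] proved that, in a ferromagnet on any finite graph, this influence of a fixed spin on another spin is largest when all fields vanish. Thus $K\le K_0$, where $K_0$ is the zero-field value. Case (a) gives $e^{4K_0}\le\theta^{-2}$, so all cross-ratios of $A$ are at most $\theta^{-4}$.

In both cases, after restoring the removed bonds,

$$X\le L^{Cn}.\tag{18}$$

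By (14), $\ln k(\varepsilon)\le Cn\ln L+2\ln(1/\varepsilon)/(n-2)$. We choose $n=4+\lfloor\sqrt{\ln(1/\varepsilon)/\ln L}\rfloor$ and apply (11). This gives result (C).

*For the models (a) and (b), with arbitrary boundary spins, the method attains (5) with a number of states and of operations at most*

$$\exp\Big[C\Big(\ln L+\sqrt{\ln L\,\ln(1/\varepsilon)}\Big)\Big],\tag{19}$$

*where $C$ depends only on $q$ and $v_*$.*

For every $\alpha>0$, the expression (19) is at most $L^{C(\alpha)}\varepsilon^{-\alpha}$. The guarantees are compared in Table 1.

**Table 1.** Proven costs on the $L\times L$ lattice.

| Method | Models | Error | Cost |
|---|---|---|---|
| Transfer matrix | all | none | $q^LL^{O(1)}$ |
| Cluster method, modified DMRG [8] | inhomogeneous | not estimated | – |
| Decay of correlations [11, 12] | exponential decay required | guaranteed | polynomial in $L$, $1/\varepsilon$ |
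| Glauber dynamics [15, 16] | homogeneous, critical | statistical | relaxation time $L^{O(1)}$ for $q=2,3$; $L^{O(\ln L)}$ for $q=4$ |
| Present method | all positive weights | guaranteed | polynomial in $L$, $k(\varepsilon)$, $\ln(1/\varepsilon)$ |
| Present method | (a), (b), including criticality | guaranteed | Eq. (19) |

## 4 Discussion and conclusion

The method has the positive weights of the cluster transfer-matrix method, and it treats all four boundaries alike. Every retained state is an actual configuration of the original spins. By (11), a factorization of the block functions with negative weights can save at most a polynomial over this restricted form.

For $m\ge L^C$, Eq. (19) says that $m$ states give an error $\exp[-c(\ln m)^2/\ln L]$ with some $c>0$. This is the form suggested for DMRG by the conformal spectrum [10]. Here it is proved without translation invariance, reflection symmetry or integrability. The only property of the models used was (18), so any nearest-neighbour model satisfying (18) has the same cost.

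Thermal averages follow from the same calculation. Multiply the weights at $t$ chosen sites by $1+\mathbf 1[\sigma_x=\gamma_x]$. This changes $X$ by at most a factor $4^t$, so (19) remains valid for fixed $t$. Ratios of partition functions and inclusion–exclusion then give the probability of any configuration $\gamma$ on these sites, with absolute error at most $3^t(e^{2\varepsilon}-1)$.

Low temperatures are reached by duality. For a zero-field Potts ferromagnet on a connected plane graph $G$ with $N_s$ sites and $N_b$ bonds,

$$Z_G(v)=q^{N_s-N_b-1}\Big(\prod_bv_b\Big)Z_{G^*}(q/v).$$

Duality exchanges free and uniformly fixed boundaries. With these boundaries, (19) therefore also holds when all $v_b\ge q/v_*$. In particular, the homogeneous Potts models with $q\le4$ are covered at every temperature.

The exponents in (11) and (19) are large, and we do not claim that they are optimal. The method has not been tested numerically and is not claimed to be faster than DMRG in practice. At a first-order transition, and in an ordered phase with arbitrary fields or boundary spins, the bounds (5) and (11) still hold, but we have not proved a polynomial estimate of $k$.
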